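\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\cC{\mathcal{C}}
\newcommand\cS{\mathcal{S}}
\newcommand\cB{\mathcal{B}}
\newcommand\cL{\mathcal{L}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fA{\mathfrak{A}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fM{\mathfrak{M}}
\newcommand\bq{\mathbf{q}}
\newcommand\eps{\varepsilon}
\newcommand\vol{\operatorname{vol}}

\begin{document}
\title[Linear correlations in short intervals]{Linear correlations of binary quadratic forms in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

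\begin{abstract}
Let $R_{f_1},\dots,R_{f_t}$ be the representation functions of positive definite binary quadratic forms. Matthiesen evaluated
$$\sum_{n\in K\cap\Z^d}R_{f_1}(\psi_1(n))\cdots R_{f_t}(\psi_t(n))$$
up to an error $o(N^d)$, where the $\psi_i$ form a finite complexity system of affine-linear forms with values in $[0,N]$ on the convex body $K$. We show that her formula holds with a power saving as soon as $K$ contains a ball of radius $N^{1/3+\eps}$. The discriminants and the linear coefficients may grow like a small power of $N$. The proof bounds all Gowers norms in short intervals and uses no nilsequences.

As an application we evaluate $\sum_n\prod_iR_{f_i}(n+P_i(y))$ with a power saving for almost all $y$, for a class of polynomial families that includes all quadratic ones with non-constant differences.
\end{abstract}

\maketitle

\section{Introduction}

The number of representations of an integer as a sum of two squares has mean value $\pi$. By Sierpi\'nski's estimate in the circle problem, this mean value is attained, with a power saving, on every interval $[N,N+H]$ with $H\geq N^{1/3+\eps}$. Later work has lowered the exponent only slightly; see for instance \cite{huxley}. We show that intervals of this length also suffice to count linear patterns of any finite complexity, again with a power saving.

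For a positive definite integral binary quadratic form $f$, let $R_f(n)$ count the solutions of $f(x,y)=n$, and let $\rho_{f,n}(q)$ count the solutions modulo $q$. Let $f_1,\dots,f_t$ be such forms, of discriminants $D_1,\dots,D_t$. Let $\Psi=(\psi_1,\dots,\psi_t):\Z^d\to\Z^t$ be a system of affine-linear forms of \emph{finite complexity}, meaning that the linear parts $\dot\psi_i$ are non-zero and pairwise linearly independent. For fixed primitive $f_i$, fixed $\dot\psi_i$, and convex $K\subset[-N,N]^d$ with $\Psi(K)\subset[0,N]^t$, Matthiesen \cite[Thm 1.1]{m1} proved that
\begin{equation}\label{old}
\sum_{n\in K\cap\Z^d}\prod_{i=1}^tR_{f_i}(\psi_i(n))=\beta_\infty\prod_p\beta_p+o(N^d),
\end{equation}
where
$$\beta_\infty=\vol(K)\prod_{i=1}^t\frac{2\pi}{\sqrt{|D_i|}},\qquad
\beta_p=\lim_{m\to\infty}\E_{n\in(\Z/p^m\Z)^d}\prod_{i=1}^t\frac{\rho_{f_i,\psi_i(n)}(p^m)}{p^m}.$$
This gives no rate of convergence, and it has content only when $\vol(K)\gg N^d$.

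\subsection*{Notation}
We write $[N]=\{1,\dots,N\}$ and $e(x)=e^{2\pi ix}$. The symbol $\E$ denotes an average, $\tau$ the divisor function, $\cC$ complex conjugation, and $\|\xi\|$ the distance from $\xi$ to $\Z$. A function $u$ is \emph{$1$-bounded} if $|u|\leq1$. Quadratic forms are integral, binary and positive definite, but need not be primitive. We take them to be reduced.

On a finite abelian group we put $\|u\|_2^2=\E|u|^2$ and define the Gowers norms by
$$\|u\|_{U^n}^{2^n}=\E_{x,s_1,\dots,s_n}\prod_{\omega\in\{0,1\}^n}\cC^{|\omega|}u(x+\omega\cdot s).$$
We need two standard inequalities \cite[App.~B]{gt}. The first is
\begin{equation}\label{gcs}
\Big|\E_{x,s}\prod_\omega u_\omega(x+\omega\cdot s)\Big|\leq\prod_\omega\|u_\omega\|_{U^n}.
\end{equation}
For the second, call a function of $x_1,\dots,x_n$ \emph{degenerate} if it is an average of products of $1$-bounded functions, each of which omits at least one variable. If $b$ is degenerate and the $x_i$ are independent random variables, with independent copies $x_i^0,x_i^1$, then
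\begin{equation}\label{box}
|\E\,\Phi(x)b(x)|^{2^n}\leq\E\prod_\omega\cC^{|\omega|}\Phi(x_1^{\omega_1},\dots,x_n^{\omega_n}).
\end{equation}
For uniform $x_i$ and $\Phi=u(x_1+\dots+x_n)$, the right hand side is $\|u\|_{U^n}^{2^n}$.

\subsection*{Methods}
As in \cite{gt,m1}, the problem reduces to bounding the Gowers norms of a function $G$, which here is the difference between $R_f$ and an approximant on a short interval. The usual next step is the inverse theorem. Even its quasipolynomial form, due to Leng, Sah and Sawhney \cite{lss}, loses too much to give a power saving. We show instead that if $\|G\|_{U^{k+1}}$ is large, then so is $\|G\|_{U^k}$, with only a polynomial loss. There are three steps.
\begin{enumerate}
\item The lattice points in a thin annulus are covered by short, nearly tangential segments. Hence any function that correlates with $G$ has a large mean along a short progression $ay^2+by+c$, for a \emph{dense} set of leading coefficients $a$. We have no control over $b$ and $c$.
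\item We apply this to an iterated dual function of $G$, built so that $b$ and $c$ can be replaced by uniformly random coefficients.
\item The resulting statement concerns $k$ random quadratic polynomials. We remove them one at a time, using ordinary Fourier analysis and the full rank of set inclusion matrices.
\end{enumerate}
The first step adapts the decomposition of the hyperbola by Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite{mstt}. Lowering the degree of a Gowers norm is a strategy due to Peluse \cite{peluse} and Peluse and Prendiville \cite{pp}. So is the device of replacing a function by a dual function, which Manners \cite{manners} calls stashing.

\subsection*{Results}

\begin{theorem}\label{main}
Let $d,t\geq1$ and $0<\eps\leq1/2$. There is $\delta=\delta(d,t,\eps)>0$ with the following property. Let $f_1,\dots,f_t$ be positive definite binary quadratic forms with $|D_i|\leq N^\delta$. Let $\Psi:\Z^d\to\Z^t$ be a finite complexity system whose linear coefficients are at most $N^\delta$ in absolute value. Let $K\subset\R^d$ be a convex body with $\Psi(K)\subset[0,N]^t$, and let $K^+$ be the set of points within distance $N^{1/3+\eps}$ of $K$. Then
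$$\sum_{n\in K\cap\Z^d}\prod_{i=1}^tR_{f_i}(\psi_i(n))
=\beta_\infty\prod_p\beta_p+O_{d,t,\eps}\bigg(\frac{N^{-\delta}\vol(K^+)}{\sqrt{|D_1\cdots D_t|}}\bigg).$$
In particular, the error is $O(\beta_\infty N^{-\delta})$ whenever $K$ contains a ball of radius $N^{1/3+\eps}$.
\end{theorem}

In the setting of \eqref{old} the error is $O(N^{d-\delta})$. The theorem also counts, for example, weighted $t$-term progressions of sums of two squares inside every interval $[N,N+N^{1/3+\eps}]$. Since the discriminants may grow, it applies to forms whose values have polynomially small density.

For four linear forms in two variables and sums of two squares, Heath-Brown \cite{hb} and de la Bret\`eche and Browning \cite{bb} save a power of $\log N$ in \eqref{old}. The extensions of \eqref{old} in \cite{m2,m3} are qualitative. The closest result in short intervals is \cite[Thm 1.5]{mstt}, which gives Gowers uniformity of the divisor function in intervals of length $N^{1/3+\eps}$, without a rate. A variant of that work for sums of two squares is sketched in \cite[App.~A]{mstt}. For the primes, quantitative bounds in intervals of length $N^{5/8+\eps}$ are due to Ter\"av\"ainen \cite{ter}.

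Our second result concerns correlations of infinite complexity.

\begin{theorem}\label{poly}
Fix $\eps>0$, $t\geq2$, forms $f_1,\dots,f_t$, and polynomials $P_1=0,P_2,\dots,P_t\in\Z[y]$ with $\deg(P_i-P_j)\geq m\geq1$ for all $i\neq j$. There is $\delta>0$ such that the following holds. Suppose that $Y^m\geq N^{1/3+\eps}$ and that $|P_i(y)|\leq N$ for all $i$ and all $y\in[Y]$. Then, for all but $O(YN^{-\delta})$ values $y\in[Y]$,
$$\sum_{N<n\leq2N}\prod_{i=1}^tR_{f_i}(n+P_i(y))=N\prod_{i=1}^t\frac{2\pi}{\sqrt{|D_i|}}\prod_p\beta_p(y)+O(N^{1-\delta}),$$
where $\beta_p(y)$ is the local factor of the system $n\mapsto(n+P_i(y))_i$.
\end{theorem}

The range for $Y$ is non-empty, for small $\eps$, whenever all degrees are less than $3m$. The pattern $n,n+y,n+2y,n+y^2$ is an example. For the primes, Matthiesen, Ter\"av\"ainen and Wang \cite{mtw} save an arbitrary power of $\log N$ when all differences $P_i-P_j$ have the same degree. It is the short intervals that allow unequal degrees here.

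One expects Theorem \ref{main} to hold with any positive exponent in place of $1/3$, and the formula in Theorem \ref{poly} to hold for all fixed distinct shifts. We prove neither. The segments in step (1) stop covering the annulus at the exponent $1/3$, and fixed shifts are not controlled by Gowers norms. Our exponents $\delta$ are effective but very small.

\section{An approximant for the representation function}

Let $f=ax^2+bxy+cy^2$ have discriminant $D$. Since $4af(x,y)$ is the norm of $2ax+by+y\sqrt D$, we have $R_f(n)\leq6\tau(4an)$ for $n\geq1$. Put
$$\fg_f(r,q)=\E_{x,y\bmod q}\,e\Big(\frac{rf(x,y)}q\Big),\qquad
\fa_f(q,n)=\sum_{\substack{r\bmod q\\(r,q)=1}}\fg_f(r,q)e\Big(-\frac{rn}q\Big).$$
The function $\fa_f(q,n)$ is real, multiplicative in $q$ and $q$-periodic in $n$. By orthogonality,
\begin{equation}\label{rho}
\sum_{q'|q}\fa_f(q',n)=\frac{\rho_{f,n}(q)}q.
\end{equation}
Our approximant is the truncated singular series
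$$R_{f,T}(n)=\frac{2\pi}{\sqrt{|D|}}\sum_{q\leq T}\fa_f(q,n).$$

\begin{lemma}\label{gauss}
For $(r,q)=1$ we have $|\fg_f(r,q)|\leq(q^2,D)^{1/2}/q$. Moreover,
$$|\fa_f(q,n)|\leq(q^2,D)^{1/2}\,\frac{(q,8Dn)}q.$$
\end{lemma}

\begin{proof}
Squaring out bounds $q^2|\fg_f(r,q)|^2$ by the size of the kernel modulo $q$ of the Hessian of $f$. This matrix has determinant $|D|$, so its kernel has at most $(q^2,D)$ elements.

For the second bound we may assume that $q$ is a power of a prime $p$. If $p\nmid2D$, then $f$ can be diagonalised modulo $q$. Thus $\fg_f(r,q)$ is a product of two quadratic Gauss sums and does not depend on $r$. The claim follows from the bound $(q,n)$ for the Ramanujan sum.

If $p|2D$, we use that $\fg_f(r,q)$ is unchanged when $r$ is multiplied by the square of a unit. It therefore depends only on $r$ modulo $(q,8D)$. Hence $\fa_f(q,n)=0$ unless $q|8Dn$, and in that case the first bound suffices.
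\end{proof}

The lemma gives $R_{f,T}(n)\ll\tau(8|D|n)\log 2T$ and
\begin{equation}\label{mean}
|D|^{-1/2}\,\E_{n\bmod q}|\fa_f(q,n)|\ll|D|\,\tau(q)/q.
\end{equation}
In particular, $R_f$ and $R_{f,T}$ are both $O(N^{o(1)})$ on $[N]$ if $|D|,T\leq N$.

Everything else will follow from the next estimate, which is proved in Sections \ref{s-annuli}--\ref{s-end}.

\begin{theorem}[Uniformity estimate]\label{unif}
For every $k\geq2$ there is $\gamma=\gamma(k)>0$ such that the following holds. Let $H\leq N$ and $T$ be positive integers with $|D|\leq T\leq(H^3/N)^\gamma$. Let $M\in(H,2H]$ be prime, and let $I\subset[N]$ be an interval of at most $H$ integers, viewed as a subset of $\Z/M\Z$. Then
$$\|(R_f-R_{f,T})1_I\|_{U^k(\Z/M\Z)}\ll_k|D|N^{o(1)}T^{-\gamma}.$$
\end{theorem}

\section{Local factors and the reduction to the uniformity estimate}

We first evaluate the correlations of the approximants. A \emph{box of side $W$} is a translate of $[W]^d$ in $\Z^d$.

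\begin{lemma}[Local factors]\label{local}
Let $\psi_1,\dots,\psi_t:\Z^d\to\Z$ be non-constant affine-linear forms. Let $e_i$ be the greatest common divisor of the coefficients of $\dot\psi_i$, and put $\Theta=\prod_i8|D_i|e_i$. Let $\Theta'$ be a positive integer such that, for $p\nmid\Theta\Theta'$ and $i\neq j$, the common zeros of $\psi_i$ and $\psi_j$ modulo $p$ have density at most $p^{-2}$. Then $\prod_p\beta_p\ll\Theta^3\tau(\Theta')^{O(1)}$, and every box $\cB$ of side $W$ satisfies
$$\E_{n\in\cB}\prod_iR_{f_i,T}(\psi_i(n))=\prod_i\frac{2\pi}{\sqrt{|D_i|}}\prod_p\beta_p
+O\bigg(\frac{\Theta^3\tau(\Theta')^{O(1)}}{T^{1/3}}+\frac{T^{2t}}W\bigg).$$
The implied constants depend only on $d$ and $t$.
\end{lemma}

\begin{proof}
For $\bq=(q_1,\dots,q_t)$ with least common multiple $[\bq]$, let $\fA(\bq)$ be the mean of $\prod_i\fa_{f_i}(q_i,\psi_i(n))$ over $n$ modulo $[\bq]$. By periodicity and the bound $|\fa_f|\leq|D|^{1/2}$, the average in question equals
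$$\prod_i\frac{2\pi}{\sqrt{|D_i|}}\sum_{\bq\in[T]^t}\fA(\bq)+O(T^{2t}/W).$$
The function $\fA$ is multiplicative. By \eqref{rho}, its sum over $q_1,\dots,q_t|p^m$ is the average that defines $\beta_p$. It therefore suffices to prove that
\begin{equation}\label{euler}
\sum_\bq|\fA(\bq)|[\bq]^{1/3}\ll\Theta^3\tau(\Theta')^{O(1)}.
\end{equation}
Suppose that $[\bq]=q_i=p^j$, and let $v_p$ be the $p$-adic valuation. The mean of $(p^j,\psi_i(n))$ is at most $(j+1)p^{v_p(e_i)}$, so Lemma \ref{gauss} yields
$$|\fA(\bq)|\leq p^{2v_p(\Theta)}(j+1)p^{-j}.$$
Suppose in addition that $j=1$ and $p\nmid\Theta\Theta'$. If only $q_i$ equals $p$, then $\fA(\bq)=0$. If also $q_l=p$ for some $l\neq i$, then
$$|\fA(\bq)|\leq p^{-2}\,\E_n(p,\psi_i(n))(p,\psi_l(n))\leq4p^{-2}.$$
So the Euler factor in \eqref{euler} is always $O(p^{2v_p(\Theta)})$, and it is $1+O(p^{-4/3})$ when $p\nmid\Theta\Theta'$. This proves \eqref{euler}.
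\end{proof}

\begin{proposition}\label{vn}
Fix $d,t$ and $0<\eps\leq1/2$, and let $\nu>0$ be sufficiently small in terms of these. Put $W=\lceil N^{1/3+\eps/2}\rceil$ and $T=\lceil N^\nu\rceil$. Let $\Psi$ be a finite complexity system whose linear coefficients are bounded by an integer $L\leq T$. Let $g_1=(R_f-R_{f,T})1_{I_0}$, where $|D|\leq T$ and $I_0\subset[N]$ is an interval, and let $g_2,\dots,g_t$ be $1$-bounded. Then every box $\cB$ of side $W$ satisfies
$$\E_{n\in\cB}\prod_ig_i(\psi_i(n))\ll|D|L^dN^{o(1)}T^{-\gamma},\qquad\gamma=\gamma(t+1).$$
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Each set $\psi_i(\cB)$ lies in an interval of $H=dLW$ integers. Restrict $g_i$ to this interval and regard it as a function on $\Z/M\Z$, for a prime $M\in(H,2H]$. Since $M>2L^2$, the system still has finite complexity modulo $M$.

The Fourier coefficients of $1_\cB$ on $(\Z/M\Z)^d$ have $\ell^1$-norm $O(\log^dM)$. Up to a factor $O(L^d\log^dM)$, it thus suffices to bound
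$$\E_{n\in(\Z/M\Z)^d}\,\chi(n)\prod_ig_i(\psi_i(n))$$
for an additive character $\chi$. Choose $v_0,\dots,v_t\in(\Z/M\Z)^d$ with $\dot\psi_1(v_i)=1$ for all $i$ and $\dot\psi_i(v_i)=0$ for $i\geq2$. Replace $n$ by $n+\sum_ix_iv_i$. For fixed $n$, the product of all factors other than $g_1$ is degenerate in $x_0,\dots,x_t$. By \eqref{box} the average is at most $\|g_1\|_{U^{t+1}}$ in modulus. Theorem \ref{unif} applies, because $H\leq N$ and $H^3/N\geq N^\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{unif}]
Let $N$ be large. Take $W$ and $T$ as above, with $\nu\leq1/(12t)$, and let $\delta<\nu$. Partition $\Z^d$ into boxes of side $W$, and tile $\R^d$ by the corresponding real cubes.

Put $r=N^{1/3+\eps}$. By Steiner's formula, the points outside $K$ within distance $s$ of $K$ have a volume that is a polynomial in $s$, with non-negative coefficients and no constant term. Its linear term bounds the volume of the points inside $K$ within distance $s$ of $\partial K$. For $s\leq r$, both volumes are therefore at most $(s/r)\vol(K^+)$. So the cubes meeting $\partial K$ have total volume $O(N^{-\eps/2}\vol(K^+))$. We bound their contribution to both sides trivially.

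On a cube in the interior of $K$, all $\psi_i$ take values in $(0,N]$. There we replace the $R_{f_i}$ by $R_{f_i,T}$ one at a time, using Proposition \ref{vn}. We then apply Lemma \ref{local}, where $\Theta'$ is the absolute value of the product of one non-zero $2\times2$ minor for each pair $\dot\psi_i,\dot\psi_j$. The total error is
$$\ll N^{O(\delta)+o(1)}\big(N^{-\eps/2}+T^{-\gamma}+T^{-1/3}+T^{2t}/W\big)\vol(K^+),$$
which is acceptable for small $\delta$. Finally, if $K$ contains a ball of radius $r$, then $K^+$ lies in a translate of $2K$. This gives the last assertion.
\end{proof}

For Theorem \ref{poly} we use the one-dimensional case of the following result.

\begin{theorem}[Kravitz--Kuca--Leng {\cite[Thm 1.6]{kkl}}]\label{kkl}
Let $P_1=0,P_2,\dots,P_t\in\Z[y]$ have non-constant differences and maximal degree $m'$, and let $C'\geq1$. There are $s$ and $C$ such that the following holds. Let $u_1,\dots,u_t$ be $1$-bounded and supported on $[N]$, let $C\eta^{-C}\leq Y\leq C'N^{1/m'}$, and suppose that
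$$\Big|\sum_n\E_{y\in[Y]}\prod_iu_i(n+P_i(y))\Big|\geq\eta N.$$
Then, for every $j$,
$$\sum_n\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}u_j\Big(n+\sum_{l=1}^sb_lh_l^{\omega_l}\Big)\geq C^{-1}\eta^CN.$$
Here $b_1y^{m_1},\dots,b_sy^{m_s}$ are the leading terms of the $P_j-P_i$ with $i\neq j$, each repeated equally often, and $h_l^0,h_l^1$ range over the integers in $[-Y^{m_l},Y^{m_l}]$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{poly} from Theorem \ref{unif}]
We may assume that $\eps\leq1/2$. Let $T$ and $W$ be as in Proposition \ref{vn}, with $3N$ in place of $N$ and with $\nu$ small. For all but $O(1)$ values of $y$, the $P_i(y)$ are distinct. Lemma \ref{local}, applied to the box $(N,2N]$ with $\Theta'=\prod_{i<j}|P_i(y)-P_j(y)|$, then gives the required formula for the approximants.

Replacing one $R_{f_j}$ by $R_{f_j,T}$ produces an error $N^{o(1)}\mathcal E(y)$, where
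$$\mathcal E(y)=\sum_n\prod_ig_i(n+P_i(y)).$$
The $g_i$ are real, $1$-bounded and supported on $[3N]$, and $g_j$ is a bounded multiple of $(R_{f_j}-R_{f_j,T})1_{I_0}$ for an interval $I_0$. Define $\eta$ by $\E_y\mathcal E(y)^2=\eta N^2$. By Chebyshev's inequality, it suffices to bound $\eta$ by a negative power of $N$. We may thus assume that $Y$ exceeds a large power of $1/\eta$.

As in \cite{mtw}, we expand the square. With $u_{i,h}=g_i\,g_i(\cdot+h)$ this gives
$$\sum_{|h|\leq3N}\sum_n\E_y\prod_iu_{i,h}(n+P_i(y))=\eta N^2.$$
Theorem \ref{kkl} applies for $\gg\eta N$ values of $h$, and the sum in its conclusion is always non-negative. Hence
$$\E_{|h|\leq3N}\,\E_{|n|\leq O(N)}\,\E_{h^0,h^1}\prod_{\omega_0,\dots,\omega_s\in\{0,1\}}g_j\Big(n+\omega_0h+\sum_lb_lh_l^{\omega_l}\Big)\gg\eta^{O(1)}.$$
These $2^{s+1}$ forms in $2s+2$ variables are distinct and have the same coefficient of $n$, so they have finite complexity. Each variable ranges over an interval of length at least $N^{1/3+\eps}$. Splitting into boxes of side $W$ and using Proposition \ref{vn}, we bound the left hand side by $O(N^{o(1)}T^{-\gamma}+N^{-\eps/2})$.
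\end{proof}

\section{Lattice points in thin annuli}\label{s-annuli}

This section contains the two arithmetic inputs for Theorem \ref{unif}. We assume its hypotheses with $\gamma\leq1/30$, and we may assume that $T$ is large. From now on $Z=\Z/M\Z$. Functions on $Z$ are also regarded as $M$-periodic functions on $\Z$.

Identify $f$ with the function $|z|^2$ on a lattice $\Lambda\subset\R^2$ of covolume $\Delta=\sqrt{|D|}/2$. Thus $|z|^2$ and $2z\cdot w$ are integers for $z,w\in\Lambda$. Choose an integer $X\in[H,N]$ with $I\subset(X-H,X]$, and put
$$\ell_1=\sqrt H,\qquad\ell_2=H/\sqrt X,\qquad V=\ell_1\ell_2,\qquad J=\lceil\ell_1/\ell_2\rceil.$$
Then $\ell_2\leq\ell_1$, $T^{15}\leq V\leq H$ and $JV\asymp H$.

Divide the plane into $J$ equal sectors $S$. Let $\mathbf n_S$ be the unit vector along the axis of $S$, and let $\mathbf t_S$ be a unit vector orthogonal to it. The \emph{$S$-coordinates} of $u$ are $(u\cdot\mathbf t_S/\ell_1,\,u\cdot\mathbf n_S/\ell_2)$, and $\|u\|_S$ is their maximum norm. Since the $\mathbf n_S$ are equally spaced, every $u\neq0$ satisfies
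\begin{equation}\label{sectors}
|\{S:\|u\|_S\leq\mu\}|\ll1+J\mu\ell_2/|u|\ll1+\mu\ell_1/|u|.
\end{equation}

For integers $X-H\leq x_0<x_1\leq X$, consider the pieces
$$\Omega_S=\{z\in S:x_0<|z|^2\leq x_1\}.$$
On $\Omega_S$ we have $z\cdot\mathbf t_S\ll\sqrt X/J\leq\ell_1$ and
$$z\cdot\mathbf n_S=\sqrt X+O(H/\sqrt X+\sqrt X/J^2)=\sqrt X+O(\ell_2).$$
So in $S$-coordinates $\Omega_S$ has bounded diameter. Its boundary consists of at most two segments and two convex arcs, and hence has bounded length. For $\mu\leq1$, the points within $S$-distance $O(\mu)$ of this boundary therefore form a set of area $O(\mu V)$.

Let $\lambda_1\leq\lambda_2$ be the successive minima of $\Lambda$ for $\|\cdot\|_S$. Minkowski's theorem gives $\lambda_1\lambda_2\asymp\Delta/V$. Call $S$ \emph{exceptional} if $\lambda_1\leq V^{-2/3}$, and \emph{regular} otherwise. For regular $S$, the lattice $\Lambda$ has a fundamental domain of $S$-diameter $O(\lambda_2)=O(T^{-4})$.

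\begin{lemma}\label{exc}
The pieces in exceptional sectors have total area $O(HT^{-5})$ and contain $O(HT^{-5})$ points of $\Lambda$.
\end{lemma}

\begin{proof}
The points of $\Lambda$ are $1$-separated. Summing \eqref{sectors} over $u\in\Lambda$ with $0<|u|\leq2\mu\ell_1$ shows that $O(\mu^2H)$ sectors have $\lambda_1\leq\mu$. A piece has area $O(V)$ and contains
$$\ll(1+1/\lambda_1)(1+1/\lambda_2)\ll1/\lambda_1+V$$
lattice points. The sum of $\mu^2H(1/\mu+V)$ over dyadic $\mu\leq V^{-2/3}$ is $O(HV^{-1/3})$.
\end{proof}

\subsection*{The major arc estimate}
Write $\widehat Z=\frac1M\Z/\Z$. For $B\geq1$, let $\fM(B)$ be the set of $\xi\in\widehat Z$ within distance $B/M$ of a fraction with denominator at most $B$. Note that $|\fM(B)|\ll B^3$.

\begin{proposition}\label{major}
For $\xi\in\fM(T)$ we have
$$\sum_{n\in I}(R_f-R_{f,T})(n)e(\xi n)\ll H/T.$$
\end{proposition}

\begin{proof}
Split into residue classes and sum by parts. It suffices to show, for $q\leq T$, that the sums of $R_f$ and of $R_{f,T}$ over $x_0<n\leq x_1$, $n\equiv r\pmod q$, both equal
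$$\frac{\pi(x_1-x_0)\rho_{f,r}(q)}{q^2\Delta}+O(HT^{-3}).$$
The first sum counts points in $\rho_{f,r}(q)\leq q^2$ cosets of $q\Lambda$. For regular $S$, comparison with fundamental domains shows that each coset has $(\operatorname{area}(\Omega_S)+O(T^{-3}V))/(q^2\Delta)$ points in $\Omega_S$. Lemma \ref{exc} accounts for the other sectors.

In the second sum, the moduli $q'|q$ give the main term by \eqref{rho}, with an error $O(T)$. Every other modulus $q'\leq T$ contributes $O(q')$, by summing geometric series and using Lemma \ref{gauss}. The total error is $O(T^2)$.
\end{proof}

\subsection*{Short quadratic progressions}
Put $A=\lfloor M/T^2\rfloor$. For $F:Z\to\mathbb C$ define
$$B_F(a)=\max_{b,c\in Z}\big|\E_{y\in[T]}F(ay^2+by+c)\big|,\qquad\|F\|_*=\E_{a\in[A]}B_F(a).$$

\begin{proposition}\label{minor}
Every $1$-bounded function $F$ on $Z$ satisfies
$$\sum_{n\in I}(R_f-R_{f,T})(n)F(n)\ll|D|N^{o(1)}H\,(\|F\|_*+T^{-1})^{1/3}.$$
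\end{proposition}

\begin{proof}
Put $\kappa=\frac12(\|F\|_*+T^{-1})^{1/3}\in[T^{-1},1]$. We show that $R_f$ and $R_{f,T}$ each contribute
\begin{equation}\label{goal}
\ll|D|N^{o(1)}H(\kappa+\kappa^{-2}\|F\|_*).
\end{equation}

Write $I=(x_0,x_1]\cap\Z$ and $\lambda=\kappa/T$. The contribution of $R_f$ is the sum of $F(|z|^2)$ over $z\in\Lambda\cap\Omega_S$ and over $S$. By Lemma \ref{exc} we need only consider regular $S$.

Let $\mathcal W_S$ be the set of $w\in\Lambda$ whose $S$-coordinates lie in $[\lambda/4,\lambda/2]^2$. Since $\lambda\geq T^{-2}$, we have $|\mathcal W_S|\gg\lambda^2V/\Delta$. Each $w\in\mathcal W_S$ satisfies $\lambda\ell_1/4\leq|w|\leq\lambda\ell_1$. Hence $|w|^2\in[A]$, and by \eqref{sectors} the vector $w$ lies in only $O(1)$ of the sets $\mathcal W_S$.

For $y\in[T]$ we have $\|yw\|_S\leq\kappa$, and $O(\kappa V)$ lattice points lie within $S$-distance $\kappa$ of the boundary of $\Omega_S$. Therefore
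\begin{align*}
\sum_{z\in\Lambda\cap\Omega_S}F(|z|^2)
&=\sum_{z\in\Lambda\cap\Omega_S}\E_{y\in[T]}F(|z+yw|^2)+O(\kappa V)\\
&\ll V\big(B_F(|w|^2)+\kappa\big).
\end{align*}
Averaging over $w\in\mathcal W_S$ and summing over $S$ gives
$$\ll\kappa H+\Delta\lambda^{-2}\sum_{a\leq A}R_f(a)B_F(a),$$
which is bounded by \eqref{goal}.

We turn to $R_{f,T}$. Let $q\leq T$, and let $a\leq\kappa A$ be a positive multiple of $q$; note that $\kappa A\geq q$. The shift $n\mapsto n+ay^2$ preserves $\fa_f(q,n)$ and has size at most $\kappa M$ for $y\in[T]$. By \eqref{mean},
$$|D|^{-1/2}\sum_{n\in I}\fa_f(q,n)F(n)\ll|D|H\frac{\tau(q)}q\big(B_F(a)+\kappa\big).$$
Average over the $\gg\kappa A/q$ choices of $a$ and sum over $q$. Each $a$ occurs for at most $\tau(a)$ moduli, so we again obtain \eqref{goal}.
\end{proof}

\section{Iterated dual functions}

The quadratic form plays no further role until Section \ref{s-end}. In the present section $n\geq1$ is fixed, and all functions are $1$-bounded functions on a finite abelian group. The \emph{dual function} of a family $(u_\omega)$, indexed by the non-zero $\omega\in\{0,1\}^n$, is
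\begin{equation}\label{dual}
x\mapsto\E_s\prod_{\omega\neq0}u_\omega(x+\omega\cdot s).
\end{equation}

\begin{definition}
An \emph{$n$-scheme} $\cS$ is a finite rooted tree in which the children of each inner vertex are indexed by the non-zero $\omega\in\{0,1\}^n$. Each leaf $v$ carries an operator $\cC_v$, which is the identity or conjugation. The \emph{depth} of $\cS$ is the least distance from the root to a leaf.

Given functions $u_v$, place $\cC_vu_v$ at the leaf $v$, and place at each inner vertex the dual function of its children. The function at the root is denoted by $\cS((u_v))$, or by $\cS(u)$ if all $u_v$ equal $u$.
\end{definition}

Conjugates and compositions of schemes are again schemes.

\begin{lemma}\label{scheme}
Let $\cS$ be an $n$-scheme of depth at least $\ell\geq1$.
\begin{enumerate}
\item[(a)] There is $\theta=\theta(\cS)>0$ such that $\|\cS((u_v))\|_2\leq\min_v\|u_v\|_{U^n}^\theta$.
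\item[(b)] There are sets $I_v\subset[\ell]$ with $|I_v|<n$, and a random family $(z_v)$ of group elements, such that for all $(u_v)$ and all $x_1,\dots,x_\ell$
$$\cS((u_v))(x_1+\dots+x_\ell)=\E_z\prod_v\cC_vu_v\Big(z_v+\sum_{i\in I_v}x_i\Big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $w$ is the function \eqref{dual}, then $\|w\|_2^2\leq\|u_\omega\|_{U^n}$ for every $\omega$, by \eqref{gcs}. Also $\|w\|_{U^n}^{2^n}\leq\E|w|\leq\|w\|_2$. Apply these inequalities along the path from $v$ to the root.

(b) Expand the tree, starting at the root. Suppose that an inner vertex is to be evaluated at $z+\sum_{i\in I'}x_i$. If $|I'|<n$, use \eqref{dual} as it stands. Otherwise choose distinct $i_1,\dots,i_n\in I'$ and substitute $s_j\mapsto s_j-x_{i_j}$ in \eqref{dual}. The argument of each child then involves fewer of the $x_i$. After $\ell$ levels, every argument involves fewer than $n$ of them.
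\end{proof}

Call $\cS$ \emph{detecting}, with exponent $C$, if $\E\,u\,\cS(u)$ is real and at least $\|u\|_{U^n}^C$ for all $u$ on all finite abelian groups.

\begin{lemma}[Stashing]\label{stash}
Let $\cS$ be detecting with exponent $C$. Suppose that $|\E\,gw|\leq\|g\|_{U^n}^\theta$ for all $g$. Then $\E\,w\,\cS(w)\geq|\E\,gw|^{2C/\theta}$ for all $g$.
\end{lemma}

\begin{proof}
This follows from $|\E\,gw|^2\leq\E\,\overline ww\leq\|w\|_{U^n}^\theta$.
\end{proof}

\begin{lemma}\label{deep}
There are detecting $n$-schemes of arbitrarily large depth.
\end{lemma}

\begin{proof}
The scheme $\cS(u)=\overline u$ of depth $0$ is detecting. Given a detecting scheme $\cS$, we construct a deeper one. Start from
$$\E_{x,s}\prod_\omega u_\omega(x+\omega\cdot s)=\|u\|_{U^n}^{2^n},\qquad u_\omega=\cC^{|\omega|}u,$$
and run through the non-zero $\omega$ in a fixed order. By the symmetry of the cube, the current average equals $\E\,u_\omega w$, where $w$ is a dual function of the other $2^n-1$ functions. Replace $u_\omega$ by $\cS(w)$. By \eqref{gcs} and Lemma \ref{stash}, the new average is at least a fixed power of the old one.

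At the end $u_0=u$, and every other $u_\omega$ is the value at $u$ of a fixed scheme that is at least as deep as $\cS$. Their dual function defines the required scheme.
\end{proof}

\section{Removal of the lower order coefficients}

In this section and the next, $k\geq1$ is fixed, $G$ is a $1$-bounded function on $Z$, and $0<\eta\leq1/2$. Constants depend only on $k$. We write $x\gtrsim y$ or $y\lesssim x$ for $x\geq\eta^Cy$, and we assume that
\begin{equation}\label{large}
T\geq\eta^{-C_0},\qquad M\geq T^{C_0}
\end{equation}
for a sufficiently large constant $C_0$.

An \emph{$n$-cube} in $[T]$ is a family $y_\omega=y+\omega\cdot s$, $\omega\in\{0,1\}^n$, of elements of $[T]$. There are $\asymp T^{n+1}$ of them. We define $\|u\|_{U^n[T]}^{2^n}$ as the mean of $\prod_\omega\cC^{|\omega|}u(y_\omega)$ over these cubes; the variable in this norm is always called $y$. If $2T\leq T'\ll T$, then every cube modulo $T'$ with vertices in $[T]$ is a cube in $\Z$. So $\|u\|_{U^n[T]}$ is comparable to the norm of the extension of $u$ by zero to $\Z/T'\Z$.

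Let $\Gamma_h$ be the dual function, with $n=k$, of the family $\cC^{|\omega|}\big(G\,\overline G(\cdot+h)\big)$, and put
\begin{equation}\label{star}
G^*(x)=\E_{h\in Z}\,\overline G(x+h)\Gamma_h(x).
\end{equation}
Then $\E\,GG^*=\|G\|_{U^{k+1}}^{2^{k+1}}$.

\begin{proposition}\label{removal}
If $\|G\|_{U^{k+1}}\geq\eta$, then there is a $1$-bounded function $F$ on $Z$ such that $\E\,GF\gtrsim1$ and
$$B_F(a)\ll\E_{b,c\in Z}\|G^*(ay^2+by+c)\|_{U^{2k}[T]}\quad\text{for every }a.$$
\end{proposition}

\begin{proof}
\emph{Construction of $F$.} Put $u_h=G\,G^*(\cdot+h)$. By \eqref{star} and \eqref{gcs},
$$1\lesssim\|G^*\|_2^2=\E_h\E_x\overline{G^*(x)G(x+h)}\,\Gamma_h(x)\leq\E_h\|u_{-h}\|_{U^k}.$$
Let $\cS$ be a detecting $k$-scheme and $\cS'$ a detecting $(k+1)$-scheme, both of depth at least $\ell=(k+1)(2k+1)$. For $1$-bounded functions $g_v$, indexed by the leaves of $\cS$, put
$$\Phi(h,x)=\cS\big((G\,g_v(\cdot+h))_v\big)(x),\qquad\cL=\E_{h,x}u_h(x)\Phi(h,x).$$
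If every $g_v$ equals $G^*$, then $\cL\gtrsim1$, because $\cS$ is detecting. For arbitrary $g_v$, Lemma \ref{scheme}(a) gives $|\cL|\leq\E_h\|G\,g_v(\cdot+h)\|_{U^k}^\theta$, while \eqref{gcs} gives
$$\E_h\|G\,g_v(\cdot+h)\|_{U^k}^{2^k}\leq\|g_v\|_{U^{k+1}}.$$
Hence $|\cL|\leq\|g_v\|_{U^{k+1}}^{\theta'}$ for every $v$, with a constant $\theta'>0$.

In the expansion of $\cL$, the function $g_v$ occurs once, at a uniformly distributed argument. So $\cL$ or its conjugate has the form $\E\,g_vw$, where $w$ is $1$-bounded and does not depend on $g_v$. By Lemma \ref{stash} we may replace $g_v$ by $\cS'(w)$ and retain $\cL\gtrsim1$. We do this for each leaf in turn, so that every $g_v$ becomes a value of $\cS'$. We then define
$$F(x)=\E_hG^*(x+h)\Phi(h,x).$$
Thus $\E\,GF=\cL\gtrsim1$.

\emph{The bound for $B_F(a)$.} Let $P(y)=ay^2+b_0y+c_0$. For each $y$ we have
\begin{equation}\label{FP}
F(P(y))=\E_{b,c\in Z}\,G^*(P(y)+by+c)\,\Phi(by+c,P(y)).
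\end{equation}
Fix $b$ and $c$, and substitute $y=y_1+\dots+y_{2k}$. We claim that $\Phi(by+c,P(y))$ is degenerate in $y_1,\dots,y_{2k}$.

Write $P(y)=x_1+\dots+x_\ell$ as a sum of monomials, each involving at most two of the $y_j$. By Lemma \ref{scheme}(b), $\Phi(by+c,P(y))$ is an average of products of the functions
$$G\Big(z_v+\sum_{i\in I_v}x_i\Big),\qquad g_v\Big(z_v+c+\sum_{i\in I_v}x_i+by_1+\dots+by_{2k}\Big)$$
and their conjugates, where $|I_v|\leq k-1$. The first involves at most $2k-2$ of the $y_j$. The argument of the second is a sum of at most $3k+1\leq\ell$ terms, so we may apply Lemma \ref{scheme}(b) to $\cS'$. Each resulting factor involves at most $k$ of these terms, and at most $k-1$ of those are monomials $x_i$. It therefore involves at most $2(k-1)+1<2k$ of the $y_j$. This proves the claim.

Let $u(y)=G^*(P(y)+by+c)1_{[T]}(y)$. Let $y_2,\dots,y_{2k}$ range over $[T]$, and $y_1$ over the integers in $(-(2k-1)T,T]$. Every $y\in[T]$ then has exactly $T^{2k-1}$ representations as $y_1+\dots+y_{2k}$, and distinct sums are incongruent modulo $4kT$. The range conditions are degenerate, since each involves one variable. So \eqref{box}, applied in $\Z/4kT\Z$, gives
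$$\E_{y\in[T]}u(y)\Phi(by+c,P(y))\ll\|u\|_{U^{2k}[T]}.$$
Insert this into \eqref{FP}, and note that $(b_0+b,c_0+c)$ is uniform on $Z^2$.
\end{proof}

Next we pass from one polynomial to $k$ independent ones. Define
$$\sigma(h_1,\dots,h_k)=\E_{x\in Z}\prod_{\omega\in\{0,1\}^k}\cC^{|\omega|}G(x+\omega\cdot h).$$
Let $P(y)=ay^2+by+c$ be the random polynomial whose coefficients are independent and uniform subject to $|a|\leq A$ and $b,c\in Z$. Let $Q$ be the difference of two independent copies of $P$. For $j\in[k]$ put
$$\Sigma_j=\E\,\big\|\sigma(Q_1(y),\dots,Q_j(y),h_{j+1},\dots,h_k)\big\|_{U^{2j}[T]}^{2^{2j}},$$
where the $Q_i$ are independent copies of $Q$, and the $h_i$ are independent and uniform in $Z$.

\begin{lemma}\label{polar}
If $\E_{a\in[A]}\E_{b,c\in Z}\|G^*(ay^2+by+c)\|_{U^{2k}[T]}\gtrsim1$, then $\Sigma_k\gtrsim1$.
\end{lemma}

\begin{proof}
Let $P_1,\dots,P_k$ be independent copies of $P$. The leading coefficient of their sum takes each value in $[A]$ with probability $\gg1/A$. By positivity and H\"older's inequality,
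$$\E_{(y_\omega)}\E_{P_1,\dots,P_k}\prod_\omega\cC^{|\omega|}G^*\big(P_1(y_\omega)+\dots+P_k(y_\omega)\big)\gtrsim1,$$
where $(y_\omega)$ runs over the $2k$-cubes. Insert \eqref{star}, with a separate variable $h_\omega$ at each vertex.

The function $\Gamma_h(x_1+\dots+x_k)$ is degenerate, by the substitution $s_i\mapsto s_i-x_i$ in \eqref{dual}. For fixed $(y_\omega)$ and $(h_\omega)$, the product of all the factors $\Gamma_{h_\omega}$ is therefore degenerate in $P_1,\dots,P_k$. We remove it by \eqref{box}. After averaging over $h_\omega$, the $2^k$ copies of $G$ at the vertex $\omega$ combine to
$$\cC^{|\omega|}\overline\sigma(Q_1(y_\omega),\dots,Q_k(y_\omega)),\qquad Q_i=P_i^1-P_i^0.$$
By H\"older's inequality, $\Sigma_k$ is thus at least the $2^k$-th power of the average above.
\end{proof}

\section{Lowering the degree}

The following lemma says that if $\phi(y)$, $y\phi(y)$ and $y^2\phi(y)$ all behave like polynomials of degree less than $n+2$, then $\phi$ behaves like one of degree less than $n$. Its proof uses Gottlieb's theorem \cite{gottlieb}: for $i\leq j\leq\ell-i$, the inclusion matrix of $i$-subsets against $j$-subsets of $[\ell]$ has rank $\binom\ell i$ over $\mathbb Q$.

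\begin{lemma}\label{freq}
Let $0\leq n\leq2k$, $E\subset[T]$ and $\phi:E\to\widehat Z$. Put $u_Q(y)=1_E(y)e(\phi(y)Q(y))$, and suppose that $\E_Q\|u_Q\|_{U^{n+2}[T]}\gtrsim1$. Then $\gtrsim T^{n+1}$ of the $n$-cubes lie in $E$ and satisfy
$$\sum_\omega(-1)^{|\omega|}\phi(y_\omega)\in\fM(\eta^{-C}).$$
\end{lemma}

\begin{proof}
\emph{Step 1: a larger cube.} Put $\ell=2n+3$ and $\phi_j(y)=y^j\phi(y)$ for $j=0,1,2$. Regard $E$ as a subset of $\Z/2T\Z$. Let $\cS$ be a detecting $(n+2)$-scheme of depth at least $\ell$, so that $\E_Q\E\,u_Q\cS(u_Q)\gtrsim1$ in this group. Expand by Lemma \ref{scheme}(b), average over $Q$, and fix a suitable $(z_v)$. This gives
$$\E_{x\in(\Z/2T\Z)^\ell}\,1_{\theta_0(x)=\theta_1(x)=0}\,\big|\E_{|a|\leq A}e(a\theta_2(x))\big|^2\gtrsim1,$$
where
$$\theta_j(x)=\phi_j(x_1+\dots+x_\ell)+\sum_v\pm\phi_j\Big(z_v+\sum_{i\in I_v}x_i\Big),\qquad|I_v|\leq n+1.$$
Here the summand is zero unless all arguments lie in $E$.

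Hence a proportion $\gtrsim1$ of all $x$ have $\theta_0(x)=\theta_1(x)=0$ and $\|\theta_2(x)\|\lesssim1/A$. By \eqref{box}, for a proportion $\gtrsim1$ of the pairs $(x^0,x^1)$ this holds at all $2^\ell$ points $(x_i^{\omega_i})_i$. The sums $y_\omega=\sum_ix_i^{\omega_i}$ then form an $\ell$-cube $y+\omega\cdot s$ in $E$. We obtain $\gtrsim T^{\ell+1}$ cubes in this way. After discarding at most half of them, we may assume that $|s_i|\gtrsim T$ for all $i$.

Identify $\omega$ with a subset of $[\ell]$. For $J\subset[\ell]$ put
$$\partial_J\phi=\sum_{\omega\subset J}(-1)^{|J|-|\omega|}\phi(y_\omega).$$
When $|J|=n+2$, this alternating sum annihilates each term of $\theta_j$ indexed by a leaf $v$. So each of our cubes satisfies
\begin{equation}\label{faces}
\partial_J\phi_0=\partial_J\phi_1=0,\qquad\|\partial_J\phi_2\|\lesssim T^2/M\qquad(|J|=n+2).
\end{equation}

\emph{Step 2: linear algebra on one cube.} The product rule reads
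\begin{equation}\label{leibniz}
\partial_J\phi_{j+1}=y_J\,\partial_J\phi_j+\sum_{i\in J}s_i\,\partial_{J\setminus\{i\}}\phi_j.
\end{equation}
Put $\alpha_J=\big(\prod_{i\notin J}s_i\big)\partial_J\phi$. Take $|J|=n+2$ and $j=0$ in \eqref{leibniz}, and multiply by $\prod_{i\notin J}s_i$. By \eqref{faces},
$$\sum_{J'\subset J,\ |J'|=n+1}\alpha_{J'}=0.$$
By Gottlieb's theorem, a bounded positive integer annihilates each $\alpha_{J'}$ with $|J'|=n+1$. Since $M$ is a large prime and $0<|s_i|<M$, it follows that $\partial_{J'}\phi=0$ for these $J'$.

Now apply \eqref{leibniz} twice to $\partial_J\phi_2$. Only derivatives of order $n$ survive, and \eqref{faces} gives
$$\Big\|2\sum_{J'\subset J,\ |J'|=n}\alpha_{J'}\Big\|=\Big\|\Big(\prod_{i\notin J}s_i\Big)\partial_J\phi_2\Big\|\lesssim\frac{T^{\ell-n}}M\qquad(|J|=n+2).$$
A second application of Gottlieb's theorem yields a positive integer $C_1$, depending only on $n$, such that
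\begin{equation}\label{approx}
\|m\,\partial_{[n]}\phi\|\lesssim T^{\ell-n}/M,\qquad m=C_1s_{n+1}\cdots s_\ell.
\end{equation}

\emph{Step 3: the denominator.} We finish with a variant of Vinogradov's lemma. The quantity $\partial_{[n]}\phi$ depends only on the $n$-cube given by $y,s_1,\dots,s_n$. There are $\gtrsim T^{n+1}$ such $n$-cubes that extend to one of our $\ell$-cubes in $\gtrsim T^{\ell-n}$ ways. Fix one of them.

For each extension we have $T^{\ell-n}\lesssim|m|\ll T^\ell$. So \eqref{approx} provides a fraction with denominator $m$ at distance $\lesssim1/M$ from $\partial_{[n]}\phi$. Distinct fractions of this kind are $\gg T^{-2\ell}$ apart. By \eqref{large} they all coincide, and their reduced denominator $q$ divides every $m$ that occurs.

If $q|m$, then one of $s_{n+1},\dots,s_\ell$ is a non-zero multiple of some divisor $q'\geq(q/C_1)^{1/\ell}$ of $q$. This happens for $O(\tau(q)q^{-1/\ell}T^{\ell-n})$ extensions. Hence $q\lesssim1$, and $\pm\partial_{[n]}\phi\in\fM(\eta^{-C})$.
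\end{proof}

\begin{proposition}\label{descent}
Suppose that $\Sigma_k\gtrsim1$. If $k\geq2$, then $\|G\|_{U^k}\gtrsim1$. If $k=1$, then $|\E_xG(x)e(\xi x)|\gtrsim1$ for some $\xi\in\fM(\eta^{-C})$.
\end{proposition}

\begin{proof}
Suppose that $\Sigma_j\gtrsim1$ for some $j\in[k]$, and put $n=2j-2$. Given $Q_1,\dots,Q_{j-1}$ and $h_{j+1},\dots,h_k$, write
$$\sigma_y(h)=\sigma(Q_1(y),\dots,Q_{j-1}(y),h,h_{j+1},\dots,h_k).$$
This has the form $\E_xw_y(x)\overline{w_y(x+h)}$ with $w_y$ $1$-bounded. By Parseval's identity,
$$\sigma_y(h)=\sum_{\xi\in\widehat Z}\mu_y(\xi)e(\xi h),\qquad\mu_y\geq0,\quad\sum_\xi\mu_y(\xi)\leq1.$$

Choose $E$ and $\phi$ at random, independently for each $y\in[T]$. With probability $\mu_y(\xi)$, put $y$ into $E$ and set $\phi(y)=\xi$. With the remaining probability, leave $y$ out of $E$. The expectation of $1_E(y)e(\phi(y)h)$ is then $\sigma_y(h)$. All but a proportion $O(1/T)$ of cubes have distinct vertices, so
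$$\E\,\|1_E(y)e(\phi(y)Q_j(y))\|_{U^{n+2}[T]}^{2^{n+2}}=\Sigma_j+O(1/T)\gtrsim1.$$
Since $E$ and $\phi$ are independent of $Q_j$, Lemma \ref{freq} applies with probability $\gtrsim1$. As $|\fM(\eta^{-C})|\lesssim1$, there is a fixed $\xi\in\fM(\eta^{-C})$ such that the event
\begin{equation}\label{event}
y_\omega\in E\text{ for all }\omega,\qquad\sum_\omega(-1)^{|\omega|}\phi(y_\omega)=\xi
\end{equation}
has probability $\gtrsim1$. This probability is over all the random choices above and a uniformly random $n$-cube.

If $j\geq2$, then by orthogonality the probability of \eqref{event} equals
$$\E\,\E_{h\in Z}\,e(-\xi h)\,\|1_E(y)e(\phi(y)h)\|_{U^n[T]}^{2^n}\leq\Sigma_{j-1}+O(1/T).$$
So $\Sigma_{j-1}\gtrsim1$, and by induction we reach $j=1$. In that case $\mu_y$ does not depend on $y$, and the probability of \eqref{event} is
$$\E\,\mu_y(\xi)=\E_{h_1,\dots,h_k}\sigma(h_1,\dots,h_k)e(-\xi h_1)\gtrsim1.$$
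For $k=1$ this average is $|\E_xG(x)e(\xi x)|^2$. For $k\geq2$ we have
$$\E_{h_2,\dots,h_k}\sigma(h_1,\dots,h_k)=\|G\,\overline G(\cdot+h_1)\|_{U^{k-1}}^{2^{k-1}}\geq0,$$
so the average is at most $\E\,\sigma=\|G\|_{U^k}^{2^k}$.
\end{proof}

\section{Completion of the uniformity estimate}\label{s-end}

We now prove Theorem \ref{unif}. Let $\gamma$ be small in terms of $k$. The theorem is trivial for bounded $T$, so we may assume that $T$ is large and $T^{-\gamma}\leq1/2$. By Propositions \ref{major} and \ref{minor}, dividing $(R_f-R_{f,T})1_I$ by a suitable factor $O(|D|N^{o(1)})$ gives a $1$-bounded function $G$ on $Z$ such that
\begin{align}
|\E_xG(x)e(\xi x)|&\leq T^{-1}&&\text{for all }\xi\in\fM(T),\label{one}\\
|\E\,GF|^3&\leq\|F\|_*+T^{-1}&&\text{for all $1$-bounded }F.\label{two}
\end{align}

Suppose that $\|G\|_{U^{j+1}}\geq\eta$ for some $1\leq j<k$, and that \eqref{large} holds. We apply the last two sections with $j$ in place of $k$. The function $F$ from Proposition \ref{removal} has $\E\,GF\gtrsim1$, so \eqref{two} gives $\|F\|_*\gtrsim1$. The bound for $B_F(a)$ in that proposition then verifies the hypothesis of Lemma \ref{polar}. By Proposition \ref{descent}, we obtain $\|G\|_{U^j}\geq\eta^C$ if $j\geq2$. If $j=1$, we obtain a Fourier coefficient of size at least $\eta^C$ on $\fM(\eta^{-C})$.

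Now assume that $\|G\|_{U^k}\geq T^{-\gamma}$, and apply this for $j=k-1,\dots,1$. At each stage $\eta$ is a power of $T^{-\gamma}$ whose exponent depends only on $k$. Since $T\leq H^{2\gamma}$, condition \eqref{large} holds throughout if $\gamma$ is small enough. We arrive at a constant $C=C(k)$ and a frequency $\xi\in\fM(T^{C\gamma})$ with
$$|\E_xG(x)e(\xi x)|\geq T^{-C\gamma}.$$
For $\gamma<1/C$ this contradicts \eqref{one}. Hence $\|G\|_{U^k}<T^{-\gamma}$. This proves Theorem \ref{unif}, and with it Theorems \ref{main} and \ref{poly}.\qed

\end{document}
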